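\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\CP}{{\mathbb C}P}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\ST}{{\mathcal S}}

\title{A signature obstruction to the rigidity of toric manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The cohomological rigidity problem of Masuda and Suh asks whether a toric
manifold is determined up to homeomorphism by its integral cohomology ring.
The ring does not even determine the homotopy type, and the number of homotopy
types with a given ring is not bounded in terms of the dimension.
For $n \geqslant 4$ there are $2^{n-3}$ projective toric manifolds of complex
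dimension $n$ with the same cohomology ring and Chern classes, no two of which
are homotopy equivalent. For each $n\geqslant 5$ there are arbitrarily large
such families of toric manifolds, not required to be projective. The
obstruction is a signature modulo 16.
\end{abstract}
\maketitle

\section*{Introduction}

The surgery classification of manifolds starts from a homotopy equivalence
$f:N \to M$, regarded as an element of the structure set $\ST^{TOP}(M)$.
The composition formula of Ranicki \cite{ranicki} describes how this element
depends on the choice of $f$. It was used by Kreck and L\"uck \cite{kl} to study
when the homotopy type of a non-aspherical manifold determines its homeomorphism
type. For simply-connected manifolds this is unusual, since Pontrjagin
classes can be varied within a homotopy type, so rigidity is sought within
special classes of manifolds.

A {\it toric manifold} is a compact nonsingular toric variety. It is
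simply-connected, and its cohomology ring is torsion-free and generated in
degree 2. The {\it cohomological rigidity problem} of Masuda and Suh
\cite{ms,survey} asks whether toric manifolds with isomorphic integral
cohomology rings are homeomorphic, or even diffeomorphic. The answer is known to
be positive for 2-stage generalized Bott manifolds (Choi, Masuda and Suh
\cite{cms}), for all Bott manifolds (Choi, Hwang and Jang \cite{chj}), and for
toric manifolds over the 3-dimensional polytopes of Pogorelov (Buchstaber,
Erokhovets, Masuda, Panov and Park \cite{bempp}). Masuda \cite{masuda} proved
that the equivariant cohomology algebra determines the variety.

We shall show that in general the answer is negative, and that
rigidity fails before the structure set is reached. The dimension of a toric
manifold will always be the complex dimension.

\medskip
\noindent{\bf Theorem A.}
{\it For every $n \geqslant 4$ there are $2^{n-3}$ projective toric manifolds
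of dimension $n$, no two of which are homotopy equivalent, whose integral
cohomology rings are related by isomorphisms preserving the Chern classes and a
K\"ahler class.}

\medskip
\noindent{\bf Theorem B.}
{\it For every $n \geqslant 5$ and every $k$ there are $k$ toric manifolds of
dimension $n$, no two of which are homotopy equivalent, whose integral
cohomology rings are related by isomorphisms preserving the Chern classes.}

\medskip
Theorem A also answers the symplectic form of the problem, considered by
Pabiniak and Tolman \cite{pt}. The manifolds of Theorem B all have the
cohomology ring of a product $W \times \CP^1\times \CP^{n-5}$.

Both theorems come from the difference between the Whitney sum and the tensor
product of line bundles. Write $L_a$ for the complex line bundle with first Chern
class $a$. If $ab=0$ then the bundles
$$L_a \oplus L_b~,~L_0\oplus L_{a+b}$$
have the same Chern classes, so their projectivizations have the same cohomology
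ring. The second bundle has a nowhere zero section. If the base is a real
6-dimensional manifold $N$ with $w_2(N)=a+b$, and the first bundle also has a
nowhere zero section, then
$$\tau(b)~=~\tfrac13\langle p_1(N)b-b^3,[N]\rangle~\equiv~0 \pmod{16}~.\eqno{(*)}$$
The main task is to find toric 3-folds on which $ab=0$ and $(*)$ fails.

The obstruction $(*)$ is a case of the mod 2 invariant of rank 2 bundles due to
Atiyah and Rees \cite{ar}. The closest earlier work known to me is that of
Goertsches, Konstantis and Zoller \cite{gkz}, who used the two $S^2$-bundles over
$S^6$ to show that the GKM graph of a torus action does not determine the homotopy
type. Choi and Kuroki \cite{ck} had shown that cohomological rigidity fails in the
larger class of torus manifolds. These examples are not toric varieties. I know of
no earlier toric counterexample in print, although I cannot exclude one in recent
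preprints.

\S1 recalls the cohomology of toric manifolds and proves $(*)$.

\S2 proves Theorem A, using a blow-up of the product of $\CP^1$ and a Hirzebruch
surface.

\S3 proves Theorem B, using a toric 3-fold with $c_1=2x$ and $x^2=0$.

The manifolds of \S3 are not projective. We do not settle the problem in
dimension 3, nor whether homotopy equivalent toric manifolds are
homeomorphic.

\section{Toric manifolds and the virtual signature}

We refer to Cox, Little and Schenck \cite{cls} for the following facts.
Cohomology has integer coefficients unless otherwise stated.

An $n$-dimensional toric manifold $X$ is given by a complete fan in $\R^n$ which
is {\it unimodular}, meaning that each maximal cone is spanned by a basis of
$\Z^n$. The primitive generators $v_i$ of the rays correspond to invariant
divisors, with classes $D_i \in H^2(X)$. The ring $H^*(X)$ is generated by the
$D_i$, subject to the relations
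$$\sum_i \lambda(v_i)D_i~=~0~~(\lambda \in {\rm Hom}(\Z^n,\Z))~,~~
D_{i_1}\cdots D_{i_r}~=~0~,$$
the latter whenever $v_{i_1},\dots,v_{i_r}$ do not span a cone of the fan.
The total Chern and Pontrjagin classes are
$$c(X)~=~\prod_i(1+D_i)~,~p(X)~=~\prod_i(1+D_i^2)~,$$
and the Todd genus is 1. The blow-up of $X$ along an invariant submanifold is a
toric manifold, and so is the projectivization of a sum of line bundles over $X$.
Both are projective if $X$ is projective.

Products in the top degree will be identified with integers. The {\it volume
polynomial} of $X$ is the form $V_X(y)=y^n$ on $H^2(X;\Q)$. It is preserved up to
sign by graded ring isomorphisms. It is {\it nondegenerate}: if $yy_2\cdots y_n=0$
for all $y_2,\dots,y_n \in H^2(X;\Q)$ then $y=0$, by Poincar\'e duality.

For $c \in H^2(X)$ let
$$P(c)~=~{\mathbb P}(L_0\oplus L_c) \to X~.$$
The two summands give disjoint sections of this $\CP^1$-bundle, with dual classes
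$z$ and $z+c$, and
$$H^*(P(c))~=~H^*(X)[z]/(z(z+c))~.$$
The class $\zeta=2z+c$ is the first Chern class of the tangent bundle along the
fibres. It restricts to $c$ and $-c$ on the two sections, and
$$\zeta^2~=~c^2~,~c(P(c))~=~c(X)(1+\zeta)~.$$

\begin{lemma}\label{bundle}
{\rm (i)} The bundle $L_z \oplus L_{z+c}$ over $P(c)$ has a nowhere zero
section.\\
{\rm (ii)} If $c\equiv c'\ (\bmod\,2)$ and $c^2=c'^2$ then there is an
isomorphism of $H^*(X)$-algebras $H^*(P(c))\cong H^*(P(c'))$ which sends $\zeta$
to $\zeta'$, and so preserves the Chern classes.
\end{lemma}
\begin{proof}
(i) The line bundles $L_z$, $L_{z+c}$ have sections with disjoint zero sets.\\
(ii) Send $z$ to $z'+(c'-c)/2$. Then $\zeta$ is sent to $\zeta'$, and
$4z(z+c)=\zeta^2-c^2$ is sent to $\zeta'^2-c'^2=0$.
\end{proof}

Let $N$ be a closed oriented smooth manifold of real dimension 6. The
{\it virtual signature} of $b \in H^2(N)$ is
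$$\tau(b)~=~\tfrac13(p_1(N)b-b^3) \in \Z~.$$
By the signature theorem it is the signature of any submanifold dual to $b$
(Hirzebruch \cite[\S9]{hirzebruch}).

\begin{proposition}\label{rokhlin}
Let $a,b \in H^2(N)$ be such that $w_2(N)\equiv a+b\ (\bmod\,2)$. If one of the
bundles $L_{\pm a}\oplus L_{\pm b}$ has a nowhere zero section then
$\tau(b)\equiv 0\ (\bmod\,16)$.
\end{proposition}
\begin{proof}
The four bundles are isomorphic as real bundles. Choose a smooth nowhere zero
section $(s_a,s_b)$ of $L_a\oplus L_b$, with $s_b$ transverse to the zero section.
Then $Z=s_b^{-1}(0)$ is a closed oriented smooth 4-manifold dual to $b$, with
normal bundle $L_b\vert_Z$. The section $s_a$ trivializes $L_a\vert_Z$, so
$$w_2(Z)~=~(w_2(N)+b)\vert_Z~=~a\vert_Z~=~0 \in H^2(Z;\Z_2)~.$$
The signature of a closed smooth spin 4-manifold is divisible by 16
(Rokhlin \cite{rokhlin}).
\end{proof}

\section{Projective toric manifolds}

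Let $B$ be the toric 3-fold whose fan has the rays
$$\begin{array}{l}
v_1=(1,0,0)~,~v_2=(1,1,0)~,~v_3=(0,1,0)~,~v_4=(-1,0,0)~,\\[1ex]
v_5=(0,-1,0)~,~v_6=(0,0,1)~,~v_7=(0,-7,-1)~.
\end{array}$$
Each maximal cone is spanned by $v_6$ or $v_7$ together with two cyclically
consecutive vectors among $v_1,\dots,v_5$. Omitting $v_2=v_1+v_3$ gives the
product of $\CP^1$ and the Hirzebruch surface $F_7$. Thus $B$ is the blow-up of
$\CP^1\times F_7$ along a curve, and is projective.

There is a basis $f,g,e,h$ of $H^2(B)$ with
$$D_1=f-e~,~D_2=e~,~D_3=g-e~,~D_4=f~,~D_5=g-7h~,~D_6=D_7=h~.$$
The relations
$$D_6D_7~=~D_1D_4~=~D_2D_4~=~D_2D_5~=~D_3D_5~=~D_1D_3~=~0$$
can be written as
$$h^2~=~f^2~=~ef~=~0~,~eg~=~7eh~,~g^2~=~7gh~,~e^2~=~7eh-fg~.$$
The classes $fg,fh,gh,eh$ form a basis of $H^4(B)$, and $fgh=D_4D_5D_6=1$.
The characteristic classes are
$$w_2(B)~=~e+h~,~p_1(B)~=~7eh-3fg~.$$
Write $y=\alpha f+\beta g+\gamma e+\delta h$ as $(\alpha,\beta,\gamma,\delta)$.
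Then
\begin{align}
y^2~&=~(2\alpha\beta-\gamma^2)fg+2\alpha\delta\,fh+\beta(2\delta+7\beta)gh+
\gamma(2\delta+14\beta+7\gamma)eh~,\label{square}\\
y^3~&=~21\alpha\beta^2-21\beta\gamma^2-7\gamma^3+
3\delta(2\alpha\beta-\gamma^2)~,\label{cube}\\
p_1(B)y~&=~-21\beta-7\gamma-3\delta~.\label{pont}
\end{align}
Define
$$\begin{array}{ll}
a~=~(2,1,2,-3)~,&b~=~(-8,3,-1,-12)~,\\[1ex]
c~=~a+b~=~(-6,4,1,-15)~,&c'~=~a-b~=~(10,-2,3,9)~.
\end{array}$$

\begin{proposition}\label{base}
{\rm (i)} $c^2=c'^2$ is a primitive element of $H^4(B)$, and
$c\equiv c'\equiv w_2(B)\ (\bmod\,2)$.\\
{\rm (ii)} For odd $m$ the bundles $L_{\pm ma}\oplus L_{\pm mb}$ do not have
nowhere zero sections.\\
{\rm (iii)} If $\phi$ is a graded ring automorphism of $H^*(B)$ with
$\phi(c^2)=c^2$ then $\phi(c)=\pm c$ and $\phi(c')=\pm c'$.\\
{\rm (iv)} The cubic form $V_B$ is irreducible.
\end{proposition}
\begin{proof}
(i) By \eqref{square}
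$$c^2~=~c'^2~=~-49fg+180fh-8gh+33eh~.$$
The coefficients are coprime, and $c\equiv c'\equiv e+h\ (\bmod\,2)$.

\noindent (ii) By \eqref{cube} and \eqref{pont} $b^3=196$ and $p_1(B)b=-20$.
Since $m^3-m$ is divisible by 24
$$\tau(mb)~=~-72m-196(m^3-m)/3~\equiv~8 \pmod{16}~.$$
Also $ma+mb=mc\equiv w_2(B)$, so Proposition \ref{rokhlin} applies.

\noindent (iii) We first solve $y^2=c^2$ in $H^2(B)$. The coefficient of $gh$
gives $\beta(2\delta+7\beta)=-8$. The two factors have the same parity, so both are
even. Changing the sign of $y$ if necessary, it follows that $(\beta,\delta)$ is
$(4,-15)$ or $(-2,9)$. The coefficient of $fh$ gives $\alpha=-6$ or $10$
respectively. The coefficient of $fg$ then gives $\gamma^2=1$ or $9$, and the
coefficient of $eh$ gives $\gamma=1$ or $3$. The only solutions are therefore
$\pm c$, $\pm c'$. Both $\phi(c)$ and $\phi(c')$ are solutions, and $\phi$
preserves cubes up to sign. The result follows from
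$$c^3~=~98~,~c'^3~=~-294~.$$

\noindent (iv) The form \eqref{cube} has degree 1 in $\delta$, so it could only be
reducible if $2\alpha\beta-\gamma^2$ and $21\alpha\beta^2-21\beta\gamma^2-7\gamma^3$
had a common factor. The first is irreducible and vanishes at
$(\alpha,\beta,\gamma)=(1,2,2)$, where the second has the value $-140$.
\end{proof}

Fix $n \geqslant 4$. For a subset $I \subseteq \{1,\dots,n-3\}$ let
$$c_j^I~=~\begin{cases}(2j-1)c&{\rm if}~j \in I\\
(2j-1)c'&{\rm if}~j \notin I\end{cases}$$
and define the fibre product
$$X_I~=~P(c^I_1)\times_B\dots\times_BP(c^I_{n-3})~.$$
This is a tower of projectivized sums of line bundles over $B$, so it is an
$n$-dimensional projective toric manifold. Write $z_j^I,\zeta_j^I \in H^2(X_I)$
for the classes $z,\zeta$ of the $j$th factor. Theorem A is contained in:

\begin{theorem}\label{projective}
{\rm (i)} There are ring isomorphisms $H^*(X_I)\cong H^*(X_J)$ preserving the Chern
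classes and a K\"ahler class, for all $I,J$.\\
{\rm (ii)} If $I \neq J$ then $X_I$ and $X_J$ are not homotopy equivalent.
\end{theorem}
\begin{proof}
(i) Apply Lemma \ref{bundle} (ii) and Proposition \ref{base} (i) to each factor.
The resulting isomorphism is the identity on $H^*(B)$ and sends $\zeta^I_j$ to
$\zeta^J_j$. The class $\sum_j\zeta_j^I$ is ample on the fibres of $X_I\to B$.
Hence if $A \in H^2(B)$ is a large multiple of an ample class then
$A+\sum_j\zeta_j^I$ is ample on $X_I$ for every $I$.

\noindent (ii) Let $\phi:H^*(X_I)\to H^*(X_J)$ be any graded ring isomorphism.
Write an element of $H^2(X_I;\Q)$ as
$$y+\tfrac12\sum_jt_j\zeta^I_j~~(y \in H^2(B;\Q))~.$$
The coordinate $t_j$ is the coefficient of $z^I_j$, so it is a primitive integral
linear form on $H^2(X_I)$. In the $n$th power of this element only the terms of odd
degree in every $\zeta^I_j$ contribute. Thus
$$V_{X_I}~=~\frac{n!}{6}\,t_1\cdots t_{n-3}
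\Bigl(y^3+\frac14\sum_j(2j-1)^2t_j^2\,c^2y\Bigr)~.$$
The cubic factor is irreducible, since its restriction to $t_1=\dots=t_{n-3}=0$
is $V_B$. So the $t_j$ are the only linear factors of the volume polynomial, and
$\phi$ permutes them up to sign. In particular $\phi$ preserves their common
kernel $H^2(B)$, and restricts to an automorphism of $H^*(B)$. Moreover
$$\phi(\zeta^I_j)~=~\pm\zeta^J_{\sigma(j)}+y_j$$
for a permutation $\sigma$ and classes $y_j \in H^2(B)$. The square of the left
hand side lies in $H^4(B)$, which forces $y_j=0$ and
$$(2j-1)^2\phi(c^2)~=~(2\sigma(j)-1)^2c^2~.$$
Since $c^2$ and $\phi(c^2)$ are primitive, $\sigma(j)=j$ and $\phi(c^2)=c^2$.
Proposition \ref{base} (iii) now gives
$$\phi(\zeta^I_j)~=~\pm\zeta^J_j~,~\phi(c^I_j)~=~\pm c^I_j~.$$

Suppose that $\phi$ is induced by a map $F:X_J\to X_I$. Choose $j$ belonging to
exactly one of $I,J$, and let $m=2j-1$. By Lemma \ref{bundle} (i) the sum of the
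line bundles with first Chern classes
$$(\zeta^I_j-c^I_j)/2~,~(\zeta^I_j+c^I_j)/2 \in H^2(X_I)$$
has a nowhere zero section. Pull it back along $F$, and then along a section
$B \to X_J$ on which $\zeta^J_j$ restricts to $c^J_j$. Up to sign and order the two
classes become
$$m(c+c')/2~=~ma~,~m(c-c')/2~=~mb~,$$
contradicting Proposition \ref{base} (ii).
\end{proof}

\begin{remark}{\rm
The manifolds $X_I$ all have the same stable homotopy type. Indeed, $P(c)$ is the
sphere bundle of $L_c\oplus\R$, which has a section. So $\Sigma^\infty(X_I)_+$ is
the wedge of the Thom spectra of the bundles $\bigoplus_{j \in S}L_{c^I_j}$ over $B$,
for $S \subseteq\{1,\dots,n-3\}$. Stable real bundles over $B$ are determined
by $w_2$ and $p_1$, since $B$ has the homotopy type of a complex with cells in
dimensions $0,2,4,6$. These characteristic classes do not depend on $I$.}\hfill\qed
\end{remark}

\section{Toric manifolds with the cohomology of a product}

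If $x\in H^2(X)$ and $x^2=0$ then $P(2x)$ has the cohomology ring of
$X\times \CP^1=P(0)$. We shall construct a toric 4-fold with many such classes
$x$, for which the manifolds $P(2x)$ are all different. The starting point is a
3-fold whose fan contains a twisted prism, in the manner of the classical
non-projective examples (Oda \cite[\S2.3]{oda}).

Let $\Delta_+,\Delta_-\subset\R^2$ be the triangles with vertices
$$\begin{array}{ll}
\Delta_+~:&s_1=(2,-1)~,~s_2=(-1,2)~,~s_3=(-1,-1)~,\\[1ex]
\Delta_-~:&t_1=(0,1)~,~t_2=(-1,0)~,~t_3=(1,-1)~.
\end{array}$$
The triangle $\Delta_+$ has 10 lattice points, four on each side, and $\Delta_-$
has 4 lattice points. Triangulate each using all its lattice points, and place
$\Delta_\pm$ at height $\pm1$ in $\R^3$. Join the two boundaries by a band of
12 triangles, namely
$$(s_i,t_j,t_l)~,~(s,s',t_l)~,$$
where $\{i,j,l\}=\{1,2,3\}$ and $s,s'$ are consecutive lattice points on the side
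$s_is_j$. The result is a triangulated 2-sphere with 14 vertices, mapped to $\R^3$.

\begin{proposition}\label{spin}
The cones on these triangles form a complete unimodular fan. The corresponding
toric 3-fold $Y_0$ has a class $x \in H^2(Y_0)$ with
$$c_1(Y_0)~=~2x~,~x^2~=~0~,~\tau(x)~=~-8~.$$
\end{proposition}
\begin{proof}
The cones on the triangles in $\Delta_\pm\times\{\pm1\}$ are unimodular. An edge
$(s,t)$ joining $\Delta_+$ to $\Delta_-$ meets the plane of height 0 in the ray
through $s+t$. Going round the band from $(s_1,t_2)$ these sums are
$$\begin{array}{l}
(1,-1),~(3,-2),~(2,-1),~(1,0),~(0,1),~(-1,3),\\[1ex]
(-1,2),~(-1,1),~(-1,0),~(-2,-1),~(-1,-1),~(0,-1)~.
\end{array}$$
Each cyclically consecutive pair has determinant $+1$, and the sequence goes once
round the origin. Adding a vertex of one height to the two vertices of the other
height shows that the 12 cones of the band are unimodular and coherently oriented.
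The boundaries of $\Delta_+$ and $\Delta_-$ are also traversed anticlockwise, so the
radial projection of the whole triangulated sphere to $S^2$ is orientation preserving
on each triangle. It has degree 1, since the equator is covered just once. It is
therefore a homeomorphism, and we have a complete fan.

Let $x_\pm$ be the sum of the divisor classes of the rays at height $\pm1$. The linear
relation given by the height is $x_+=x_-$. Call this class $x$, so that $c_1(Y_0)=2x$.

To prove that $x^2=0$ it is enough to show that $(x\vert_D)^2=0$ for every invariant
divisor $D$. Use $x=x_-$ if $D$ is at height $1$, and $x=x_+$ if $D$ is at height $-1$.
Then $x\vert_D$ is the sum of the curves $C_{s,t}=D_s\cap D_t$ contained in $D$, which
form a chain. Let $v,v'$ be the remaining vertices of the two triangles containing
the edge $(s,t)$, and write
$$v+v'+\mu\,(s,1)+\nu\,(t,-1)~=~0~.$$
The self-intersection of $C_{s,t}$ is $\mu$ in $D_t$ and $\nu$ in $D_s$.
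Reading indices modulo 3, the coordinates above give
$$(\mu,\nu)~=~\begin{cases}
(-2,-2)&{\rm if}~(s,t)=(s_i,t_{i+1})\\
(0,0)&{\rm if}~(s,t)=(s_i,t_{i+2})\\
(-2,0)&{\rm if}~s~\hbox{is not a vertex of}~\Delta_+~.
\end{cases}$$
The self-intersections along the chain are thus
$$\begin{array}{ll}
(-2,0)&{\rm for}~D=D_{s_i}~,\\[.5ex]
(0)&\hbox{for the other boundary points of}~\Delta_+~,\\[.5ex]
(0,-2,-2,-2)&{\rm for}~D=D_{t_i}~,
\end{array}$$
and the chain is empty for the two interior lattice points. A nonempty chain of $r$
curves has square the sum of the self-intersections plus $2(r-1)$. This is 0 in each case.

Finally, $c_1c_2=24$ because the Todd genus is 1. Since $c_1^2=0$
$$p_1(Y_0)x~=~-2c_2x~=~-c_1c_2~=~-24~,$$
and $\tau(x)=-8$.
\end{proof}

The class $x_+x_-=0$ is represented by the 12 curves $C_{s,t}$, so $Y_0$ is not projective.

For $j \geqslant 1$ let $Y_j$ be the blow-up of $Y_{j-1}$ at a fixed point, and
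continue to write $x$ for the pullback of $x$. Blowing up a point of a 3-fold changes
$c_1$ by an even class, and a submanifold dual to $x$ can be chosen to miss the
point. Hence
$$w_2(Y_j)~=~0~,~x^2~=~0~,~\tau(x)~=~-8~,~b_2(Y_j)~=~11+j~.$$
For any degree 2 cohomology class $u$ write $E_u=L_u\oplus L_{-u}$.

\begin{lemma}\label{degree}
The bundle $E_x$ over $Y_j$ is non-trivial. Its pullback along a map $N \to Y_j$ of
even degree is trivial, for any closed connected oriented manifold $N$ of real
dimension 6.
\end{lemma}
\begin{proof}
The first statement is Proposition \ref{rokhlin} with $a=b=x$.

For the second, give $Y_j$ the homotopy type of a complex with one 6-cell and with
the other cells in dimensions $0,2,4$. The $SU(2)$-bundle $E_x$ has $c_2=-x^2=0$, so
it is trivial on the 4-skeleton. It is therefore pulled back along the collapse map
$Y_j \to S^6$ from an element of
$$\pi_6(BSU(2))~=~\pi_5(S^3)~=~\Z_2~.$$
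By Hopf's theorem a map $N \to S^6$ of even degree factors up to homotopy through the
map $S^6\to S^6$ of degree 2.
\end{proof}

\begin{lemma}\label{blowup}
Let $X$ be the blow-up at a fixed point of a toric manifold $X'$ of dimension
$d\geqslant 2$ with $b_2(X')\geqslant 2$. Then $V_X$ has no linear factor.
\end{lemma}
\begin{proof}
We have $V_X(y,t)=V_{X'}(y)\pm t^d$, with $t$ the coefficient of the exceptional
divisor. A linear factor would be proportional to $t-\ell(y)$ for a linear form
$\ell$. Then $V_{X'}=\mp\ell^d$, contradicting nondegeneracy.
\end{proof}

\begin{proposition}\label{fourfold}
For each $k \geqslant 2$ there is a toric 4-fold $W$ with maps
$$\pi_j~:~W \to Y_j~~(1\leqslant j \leqslant k)$$
such that $\pi_j$ restricts to an isomorphism from an invariant divisor of $W$ onto
$Y_j$, and such that $V_W$ has no linear factor.
\end{proposition}
\begin{proof}
Let $\Sigma_j$ be the fan of $Y_j$. Choose pairwise non-proportional primitive vectors
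$r_1,\dots,r_k \in \Z^4$ and surjections $\pi_j:\Z^4\to\Z^3$ with kernels $\Z r_j$.
Since $SL_3(\Z)$ is Zariski dense in $SL_3$, we may compose $\pi_j$ with an element of
$SL_3(\Z)$ so that each $\pi_j(r_l)$ with $l\neq j$ is in the interior of a maximal cone
of $\Sigma_j$. The cones
$$\pi_1^{-1}(\sigma_1)\cap\dots\cap\pi_k^{-1}(\sigma_k)~~(\sigma_j \in \Sigma_j)$$
contain no lines, and form a complete rational fan $\Sigma$ in $\R^4$. The vector $r_j$
spans a ray of $\Sigma$. Near this ray $\Sigma$ agrees with the inverse image of
$\Sigma_j$.

Choose an integral linear form $\lambda_j$ with $\lambda_j(r_j)=1$. Let $\psi_j$ be the
function which is linear on each cone of $\Sigma_j$ and equal to 1 on the primitive
generators of the rays. For a positive integer $M$ define
$$U_j~=~\{v \in \R^4\,\vert\,\lambda_j(v)\geqslant M\psi_j(\pi_j(v))\}~.$$
If $\sigma\in\Sigma_j$ is a maximal cone then $U_j\cap\pi_j^{-1}(\sigma)$ is spanned by
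$r_j$ and the lifts to the hyperplane $\lambda_j=M$ of the generators of $\sigma$. So it is
a unimodular cone.

For large $M$ the sets $U_j$ are small conical neighbourhoods of the rays through the
$r_j$. They meet each other only in 0, and $U_j\backslash\{0\}$ meets only those cones of
$\Sigma$ which contain $r_j$. On each such cone the inequality defining $U_j$ is linear.
Cutting along the boundaries of the $U_j$ thus gives a rational fan which refines
$\Sigma$ and contains all the cones $U_j\cap\pi_j^{-1}(\sigma)$.

Every rational fan has a unimodular refinement containing all its unimodular cones
(\cite[Theorem 11.1.9]{cls}). Let $W'$ be the toric manifold of such a refinement. Each
$\pi_j$ is a map of fans, and the star of $r_j$ projects isomorphically to $\Sigma_j$.
Hence $\pi_j$ induces a map $W'\to Y_j$ which is an isomorphism on the divisor of $r_j$.
The $U_j$ do not cover $\R^4$, so some fixed point lies on none of these divisors. Let $W$
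be the blow-up at this point, and apply Lemma \ref{blowup}.
\end{proof}

Let $x_j=\pi_j^*x \in H^2(W)$. For $n \geqslant 5$ define the $n$-dimensional toric
manifolds
$$Z_j~=~P(2x_j)\times\CP^{n-5}~~(1\leqslant j\leqslant k)~.$$
Since $x_j^2=0$, Lemma \ref{bundle} (ii) identifies the cohomology ring and the Chern
classes of $Z_j$ with those of $W\times\CP^1\times\CP^{n-5}$. The generator of
$H^2(\CP^1)$ corresponds to
$$u~=~\zeta/2~=~z+x_j \in H^2(Z_j)~.$$
We have $P(2x_j)={\mathbb P}(E_{x_j})$. The tautological line in $E_{x_j}$ is $L_{-u}$,
and its orthogonal complement is $L_u$. Thus over $Z_j$
$$E_u~\cong~E_{x_j}~.\eqno{(**)}$$

The following invariant recovers $j$ from the homotopy type. Let $X$ be a space with a
class $u \in H^2(X)$. Given a map $F:N \to X$ from a closed connected oriented manifold of
real dimension 6, let $r(F)$ be the codimension in $H^2(X;\Q)$ of the subspace
$$\{y\,\vert\,\langle F^*(yy'y''),[N]\rangle=0~\hbox{for all}~y',y''\in H^2(X;\Q)\}~.$$
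Define
$$\rho(X,u)~=~\min\{r(F)\,\vert\,F^*E_u~\hbox{is non-trivial}\}~,$$
with $\rho(X,u)=\infty$ if there is no such $F$. This depends only on the homotopy type of
$X$ together with the class $\pm u$. Theorem B is contained in:

\begin{theorem}\label{many}
$\rho(Z_j,u)=11+j$, and no two of $Z_1,\dots,Z_k$ are homotopy equivalent.
\end{theorem}
\begin{proof}
Let $F:N\to Z_j$ be such that $F^*E_u$ is non-trivial. By $(**)$ and Lemma \ref{degree}
the composite
$$N \to Z_j \to W \to Y_j$$
has odd degree. The trilinear form of $F$ therefore restricts on the classes coming from
$Y_j$ to a nonzero multiple of the nondegenerate trilinear form of $Y_j$. So
$r(F)\geqslant b_2(Y_j)$.

Conversely, let $F:Y_j\to W\to Z_j$ be the inclusion of the divisor of Proposition
\ref{fourfold} followed by a section. Then $F^*E_u\cong E_x$ is non-trivial, and
$r(F)\leqslant b_2(Y_j)$. Hence $\rho(Z_j,u)=b_2(Y_j)=11+j$.

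It remains to show that a homotopy equivalence $Z_l\to Z_j$ sends $u$ to $\pm u$. Write a
degree 2 class as $y+tu+sw$, where $y\in H^2(W)$ and $w$ generates $H^2(\CP^{n-5})$. The
last term is omitted if $n=5$. The volume polynomial is a nonzero multiple of
$V_W(y)\,t\,s^{n-5}$, and $V_W$ has no linear factor. So $H^2(W)$ is the common kernel of the
linear factors, and is preserved by every graded ring isomorphism. Now
$$(y+tu+sw)^2~=~y^2+2t\,yu+2s\,yw+2ts\,uw+s^2w^2~.$$
The only primitive classes of square zero outside $H^2(W)$ are therefore $\pm u$, together
with $\pm w$ if $n=6$. In the latter case $E_w$ is pulled back from an $SU(2)$-bundle over
$\CP^1$, so it is trivial and $\rho(Z_l,w)=\infty$. Thus $u$ is sent to $\pm u$, and
$11+j=11+l$.
\end{proof}

The simplest instance of the construction already occurs in dimension 4.

\begin{example}{\rm
Let $K$ be the canonical line bundle of the toric 3-fold $Y_1$, and let $K_0=L_{-2x}$ be the
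pullback to $Y_1$ of the canonical line bundle of $Y_0$. The toric 4-folds
$${\mathbb P}(L_0\oplus K_0)~=~P(2x)~,~Y_1\times\CP^1$$
have the same cohomology ring and the same Chern classes. In particular, they have the same
Hirzebruch ${\mathcal L}$-genus. By Lemma \ref{blowup} the form $V_{Y_1}$ has no linear
factor, so as in the proof of Theorem \ref{many} every graded ring isomorphism sends $u$ to
$\pm u$. The bundle $E_u$ is trivial on $Y_1\times\CP^1$, and is non-trivial on a section of
$P(2x)$. Thus there is no homotopy equivalence
$$P(2x)\to Y_1\times\CP^1~,$$
and no element of $\ST^{TOP}(Y_1\times\CP^1)$ is represented by $P(2x)$. The obstruction is
the virtual signature $\tau(x)=-8$, which comes from the identity $c_1c_2=24$ for the Todd
genus of $Y_0$.}\hfill\qed
\end{example}

\begin{thebibliography}{99}

\bibitem{ar} M.F.Atiyah and E.Rees, {\it Vector bundles on projective 3-space},
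Invent. Math. 35, 131--153 (1976)

\bibitem{bempp} V.M.Buchstaber, N.Yu.Erokhovets, M.Masuda, T.E.Panov and S.Park,
{\it Cohomological rigidity of manifolds defined by 3-dimensional polytopes},
Russian Math. Surveys 72, 199--256 (2017)

\bibitem{chj} S.Choi, T.Hwang and H.Jang, {\it Strong cohomological rigidity of Bott
manifolds}, e-print arXiv:2202.10920

\bibitem{ck} S.Choi and S.Kuroki, {\it Topological classification of torus manifolds
which have codimension one extended actions}, Algebr. Geom. Topol. 11, 2655--2679 (2011)

\bibitem{cms} S.Choi, M.Masuda and D.Y.Suh, {\it Topological classification of
generalized Bott towers}, Trans. A.M.S. 362, 1097--1112 (2010)

\bibitem{survey} \bysame, {\it Rigidity problems in toric topology: a survey},
Proc. Steklov Inst. Math. 275, 177--190 (2011)

\bibitem{cls} D.Cox, J.Little and H.Schenck, {\it Toric varieties},
Graduate Studies in Mathematics 124, A.M.S. (2011)

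\bibitem{gkz} O.Goertsches, P.Konstantis and L.Zoller, {\it GKM manifolds are not rigid},
Algebr. Geom. Topol. 22, 3511--3532 (2022)

\bibitem{hirzebruch} F.Hirzebruch, {\it Topological methods in algebraic geometry},
3rd edition, Springer (1966)

\bibitem{kl} M.Kreck and W.L\"uck, {\it Topological rigidity for non-aspherical
manifolds}, Pure Appl. Math. Q. 5, 873--914 (2009)

\bibitem{masuda} M.Masuda, {\it Equivariant cohomology distinguishes toric manifolds},
Adv. Math. 218, 2005--2012 (2008)

\bibitem{ms} M.Masuda and D.Y.Suh, {\it Classification problems of toric manifolds via
topology}, Toric topology, Contemp. Math. 460, 273--286, A.M.S. (2008)

\bibitem{oda} T.Oda, {\it Convex bodies and algebraic geometry}, Springer (1988)

\bibitem{pt} M.Pabiniak and S.Tolman, {\it Symplectic cohomological rigidity via toric
degenerations}, e-print arXiv:2002.12434

\bibitem{ranicki} A.Ranicki, {\it A composition formula for manifold structures},
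Pure Appl. Math. Q. 5, 701--727 (2009), e-print arXiv:math/0608705

\bibitem{rokhlin} V.A.Rokhlin, {\it New results in the theory of four-dimensional
manifolds}, Dokl. Akad. Nauk SSSR 84, 221--224 (1952)

\end{thebibliography}
\end{document}
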